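\documentclass[12pt]{amsart}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amssymb}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title{Sharp Gaussian asymptotics for the height of square ice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the height of square ice at the centre of a box of size $N$ has variance $\frac3{\pi^2}\log N+O(1)$, and that all its higher cumulants stay bounded. The probability of every even height of size $o(\log N)$ is then asymptotically Gaussian. We also find the large deviation rate for all heights of order $\log N$, and the leading order of the maximum.
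\end{abstract}
\maketitle

\section{Introduction}

Square ice goes back to Pauling's model of ice \cite{Pau}. A configuration orients the edges of the square lattice so that exactly two arrows point into each vertex. Weighting the six local patterns by $a,a,b,b,c,c$ gives the six-vertex model. Square ice is the uniform case $a=b=c=1$, whose entropy was computed by Lieb \cite{Lieb}. The arrows encode the gradient of a function on the faces, so square ice is also the uniform measure on homomorphisms, that is, on functions $h:\Z^2\to\Z$ with $|h(x)-h(y)|=1$ for adjacent $x,y$.

Delocalization of this height function was proved in \cite{CPST}, and \cite{DHLRR} showed that its variance is of logarithmic order. Wu \cite{Wu} proved a central limit theorem for the height at the centre of a box of size $N$. The normalization $\sigma_N$ in that theorem is only known there to be of order $\sqrt{\log N}$, and its asymptotics are posed as an open question.

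There has since been much progress on the scaling limit. Convergence to the Gaussian free field (GFF), previously known for dimers and their perturbations \cite{Ken,GMT}, was proved in the full plane for $a=b=1$, $c\in[\sqrt3,2]$ in \cite{DKLM}. The preprint \cite{OAI} extends this to $c\in(0,2]$, with covariance $-\frac3{\pi^2}\log|x-y|$ for square ice. The preprint \cite{ADHLM} passes from the full plane to simply connected domains when $c\ge1$. These theorems concern one macroscopic scale and come with no rate. The height at a point collects contributions from $\log N$ scales, so they point to a variance $(\frac3{\pi^2}+o(1))\log N$, but to nothing finer.

In this paper we determine the logarithm of the Laplace transform of the height up to a bounded error. We use none of the GFF convergence results.

Let $\G$ be the graph on the even vertices of $\Z^2$ that joins vertices at distance $\sqrt2$. Its faces are the odd vertices. A \emph{domain} is a finite set $\Lambda$ of even vertices whose complement is connected in $\G$. Let $\P_\Lambda$ be the uniform law on homomorphisms that vanish at all even vertices outside $\Lambda$. This includes the even domains with zero boundary condition of \cite{Wu}. We write $D_N$ for the set of even vertices in $[-N,N]^2$. For $x\in\Lambda$, let $R$ be the distance from $x$ to the even vertices outside $\Lambda$, and put
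\[
v=\frac3{\pi^2}\log R .
\]

\begin{theorem}\label{t.main}
There exist $\delta>0$ and $C<\infty$ such that for every domain $\Lambda$, every $x\in\Lambda$ and every complex $z$ with $|z|\le\delta$,
\[
\E_\Lambda\big[e^{zh(x)}\big]=\exp\Big(\frac{vz^2}2+\Psi_{\Lambda,x}(z)\Big),
\]
where $\Psi_{\Lambda,x}$ is holomorphic and $|\Psi_{\Lambda,x}(z)|\le C|z|^2$. In particular,
\[
\operatorname{Var}_\Lambda h(x)=\frac3{\pi^2}\log R+O(1),
\]
and each cumulant of $h(x)$ of order at least three is bounded uniformly in $\Lambda$ and $x$.
\end{theorem}

\begin{remark}
By Esseen's inequality, the distribution function of $h(x)/\sqrt v$ is within $O(v^{-1/2})$ of the standard normal one. This is optimal, because $h(x)$ is integer valued. We do not prove that $\Psi_{\Lambda,x}$ converges; see Section \ref{s.open}.
\end{remark}

The theorem gives a local limit theorem which remains sharp far into the tails.

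\begin{theorem}\label{t.local}
The following hold as $R\to\infty$, uniformly in $\Lambda$, $x$ and the even integer $k$.
\begin{itemize}
\item[(i)] There is $\delta'>0$ such that for $|k|\le\delta'v$,
\[
\P_\Lambda[h(x)=k]=\sqrt{\frac2{\pi v}}\,\exp\Big(-\frac{k^2}{2v}+O\Big(\frac1v+\frac{k^2}{v^2}\Big)\Big).
\]
\item[(ii)] For every fixed $A$ and $|k|\le Av$, we have $\P_\Lambda[h(x)=k]=\exp(-\frac{k^2}{2v}+o(v))$.
\end{itemize}
\end{theorem}

We also sharpen the multivariate theorem of \cite{Wu}, and identify the leading order of the maximum.

\begin{theorem}\label{t.multi}
Let $x_{i,N}\in D_N$, $1\le i\le k$, be such that the $x_{i,N}/N$ converge to distinct points of $(-1,1)^2$. There is $\delta>0$ such that, uniformly in complex $|z_i|\le\delta$ and large $N$,
\[
\E_{D_N}\Big[\exp\sum_iz_ih(x_{i,N})\Big]=\exp\Big(\frac{3\log N}{2\pi^2}\sum_iz_i^2+O(1)\Big).
\]
\end{theorem}

\begin{theorem}\label{t.max}
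Under $\P_{D_N}$, $\max h/\log N$ converges in probability to $2\sqrt3/\pi$.
\end{theorem}

The proof of Theorem \ref{t.main} compares all scales at once with an exactly computable quantity. On a cylinder of circumference $L\asymp R$, the square of the Laplace transform equals, up to a bounded factor, the overlap between the leading eigenvectors of the twisted and untwisted transfer matrices. We prove this with the crossing estimates of \cite{DHLRR} and a monotone coupling in the spirit of \cite{GM,RS,Wu}. Slavnov's formula \cite{Sla} then writes the overlap in terms of determinants, which we estimate up to a bounded factor.

This overlap was analysed in \cite{KKMST} for the XXZ chain in a nonzero magnetic field, where the Bethe roots fill a bounded interval. We follow that work in extracting a Cauchy determinant. In our case the roots spread over an interval of length $\frac43\log L$ and become sparse at its ends, and the power of $L$ arises instead from a Kac--Akhiezer type formula. Control of the roots through their counting function appears in \cite{DKKMT}. Slavnov's formula, uniform inverses of Gaudin matrices and an overlap bound are also among the tools of \cite{OAI}.

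Section \ref{s.pre} collects the probabilistic tools. Theorem \ref{t.main} is proved in Sections \ref{s.main} and \ref{s.bethe}, and the other theorems in Sections \ref{s.local} and \ref{s.multi}.

\section{Preliminaries}\label{s.pre}

From now on $c,C$ denote positive constants that do not depend on the domain or on the size of the cylinder. A random variable $T$ has an \emph{exponential tail} if $\P[T>t]\le Ce^{-ct}$.

Let $G$ be a finite connected graph drawn on the sphere, with multiple edges allowed. A height function on $G$ is even on vertices and odd on faces, and its values at a vertex and an incident face differ by one. We take it uniformly at random, modulo addition of multiples of $4$. We use two graphs. The first is a large box of $\G$. The second is the \emph{cylinder}. For $L$ large and even and $m\ge2L$ a multiple of $L$, it is obtained from the columns $-m,\dots,m$ of $\Z\times\Z/L\Z$ by merging the even vertices of column $\pm m$ into one vertex $e_\pm$.

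We recall the spin representation of \cite{GP,GL}. Put $\sigma=(-1)^{h/2}$ on vertices and $s=(-1)^{(h-1)/2}$ on faces, so that $h(f)-h(a)=\sigma_as_f$ for incident $a,f$. Height functions correspond bijectively to pairs $(\sigma,s)$ in which $s$ takes equal values on the two sides of every edge $ab$ with $\sigma_a\ne\sigma_b$. The duals of these edges group the faces into components, called \emph{walls}. Given $\sigma$, the walls carry independent uniform signs.

By planar duality the number of walls is $1+\rk(\sigma^+)+\rk(\sigma^-)$, where $\rk(\sigma^\pm)$ is the dimension of the cycle space of the subgraph induced by $\{\sigma=\pm\}$. This dimension is a supermodular function of the vertex set. Hence the law of $\sigma$ satisfies the FKG lattice condition. Given the spins on any set, the other spins are positively associated and stochastically increasing in the given ones.

A \emph{$*$-path} is a sequence of vertices in which consecutive ones share a face. Let $K(a,b)$ be the least number of sign changes of $\sigma$ along a $*$-path from $a$ to $b$, and similarly for sets. If a circuit $\Gamma$ of constant sign separates $a$ from $b$, then $K(a,b)=K(a,\Gamma)+K(\Gamma,b)$.

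\begin{lemma}\label{l.walk}
Given $\sigma$, the difference $h(b)-h(a)$ is a sum of $K(a,b)$ independent uniform steps $\pm2$. Hence $\E[e^{z(h(b)-h(a))}]=\E[(\cosh2z)^{K(a,b)}]$.
\end{lemma}

\begin{proof}
Follow an optimal $*$-path. A step from $a'$ to $b'$ across a face $f$ changes $h$ by $s_f(\sigma_{a'}-\sigma_{b'})$. The $+$ vertices on the faces of one wall are joined by $+$ $*$-paths, and likewise for the $-$ vertices. So two sign changes in the same wall could be replaced by at most one. The sign changes therefore use distinct walls.
\end{proof}

Fix two vertices $o$ and $\partial$ of $G$. A \emph{domain} of $G$ is a vertex set $\Lambda$ whose complement is connected and contains $\partial$. Let $\mu^\pm_\Lambda$ be the law of $\sigma$ given that it equals $\pm$ off $\Lambda$. In the plane, $\mu_\Lambda^+$ is the law of $\sigma$ under $\P_\Lambda$. Unless stated otherwise, circuits separate $o$ from $\partial$, and the \emph{interior} of a circuit is the set of vertices strictly on the side of $o$. Given that a circuit is $+$, and given the configuration outside it, its interior $\Lambda$ has law $\mu^+_\Lambda$.

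We use the following crossing estimate.

\begin{theorem}[{\cite[Corollary 1.3]{DHLRR}}]\label{t.rsw}
For all $\rho,\eps,M>0$ there is $c>0$ such that the following holds for large $n$. Let $D\subset[-Mn,Mn]^2$ be bounded by a circuit of $\G$ at distance at least $\eps n$ from the rectangle $[-\rho n,\rho n]\times[-n,n]\subset D$. Under zero boundary condition on $D$, with probability at least $c$, the rectangle is crossed horizontally by a path of $\G$ on which $h=2$.
\end{theorem}

By symmetry and monotonicity, a rectangle is thus crossed by a $+$ path with probability at least $c$, given any spins outside a proportional neighbourhood of it. By the FKG inequality such crossings can be glued together.

Fix a large constant $n_0$. We consider three families of nested sets $\{o\}=B_0\subset B_1\subset\cdots$, and their mirror images.
\begin{itemize}
\item[(P)] In the plane, $o=x$, and $B_j$ for $j\ge1$ is the box of radius $2^jn_0$ around $x$.
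\item[(C)] On the cylinder, $o=e_-$, $\partial=e_+$, and $B_j$ consists of $e_-$ and the next $jL$ columns.
\item[(C$'$)] On the cylinder, $o=0$ and $\partial=e_-$. The $B_j$ are as in (P) up to the largest index $J$ with $2^Jn_0\le L/8$. For $i\ge1$, $B_{J+i}$ consists of $e_+$ and the columns from $-iL$ onwards.
\end{itemize}
The \emph{level} $\ell(\Lambda)$ is the largest $j$ with $B_j\subset\Lambda$, and $\ell(\emptyset)=-1$.

\begin{lemma}\label{l.rsw}
\textup{(a)} In \textup{(P)} and \textup{(C)}, given the spins off $B_{j+1}\setminus B_j$, this set contains a $+$ circuit with probability at least $c$. The same holds for $-$ circuits.

\textup{(b)} In all three settings, if $\ell(\Lambda)=j\ge0$, then under $\mu^+_\Lambda$ a $+$ path joins $\Lambda^c$ to $B_j$ with probability at least $c$.
\end{lemma}

\begin{proof}
Part (a) follows by gluing crossings. For (b), consider a ring just outside $B_{j+1}$: a square annulus of ratio $2$ if $B_{j+1}$ is a box, and a band of $L$ columns otherwise. The set $\Lambda^c$ is connected and joins $\partial$ to $B_{j+1}$, so it meets every circuit going around this ring. With unconditional probability at least $c$, there is such a $+$ circuit joined to $B_j$ by a $+$ path. This event is increasing, so it is at least as likely under $\mu_\Lambda^+$.

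On the cylinder this construction may reach an end. We therefore first condition both ends to be $+$, which has probability at least $1/2$ by FKG. We then view $G$ as a longer cylinder conditioned to be $+$ from the columns $\pm m$ outwards. Finally, if $B_j$ is a single lattice vertex, we simply use that all spins in $B_1$ are $+$ with probability at least $2^{-|B_1|}$.
\end{proof}

Under $\mu_\Lambda^+$, put $\Lambda_0=\Lambda$ and $\Gamma_0=\Lambda^c$. Let $\Gamma_t$ be the outermost circuit in $\Lambda_{t-1}$ of sign $(-1)^t$, and let $\Lambda_t$ be its interior. If there is none, put $\Gamma_t=\{o\}$ and $\Lambda_t=\emptyset$. Then $(\Lambda_t)$ is a Markov chain with nonincreasing level, absorbed at $\emptyset$. Moreover $K:=K(\partial,o)$ is the sum of the \emph{increments} $K(\Gamma_{t-1},\Gamma_t)$. By planar duality these all equal $1$, except that the last may be $0$. Let $X_i$ be the first state of level at most $i$, with $X_i=\emptyset$ for $i<0$.

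\begin{lemma}\label{l.chain}
In \textup{(P)} and \textup{(C)} the chain has the following properties, and \textup{(M2)} also holds in \textup{(C$'$)}.
\begin{itemize}
\item[(M1)] $\ell(\Lambda_0)-\ell(\Lambda_1)$ has an exponential tail.
\item[(M2)] If $\ell(\Lambda_0)\ge0$, then $\ell(\Lambda_1)<\ell(\Lambda_0)$ with probability at least $c$.
\item[(M3)] For every $M$ there is $c_M>0$ such that two chains started at levels in $[j,j+M]$ can be coupled to have the same $X_{j-3}$ with probability at least $c_M$.
\end{itemize}
\end{lemma}

\begin{proof}
(M1) and (M2) follow from Lemma \ref{l.rsw}(a) and (b). For (M3) we may assume $j\ge3$. Both configurations dominate a sample $\sigma'$ of $\mu^-_{B_j}$. Reveal the three configurations monotonically, site by site, while exploring the outermost $+$ circuit $\Gamma$ of $\sigma'$ from outside. It is $+$ for all three, so we can make them agree inside $\Gamma$. Circuits of opposite signs do not cross, so both chains pass through the outermost $-$ circuit inside $\Gamma$, and they agree from then on. By Lemma \ref{l.rsw}(a), this circuit exists and surrounds $B_{j-2}$ with probability at least $c$.
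\end{proof}

By (M2), the numbers of steps spent at the various levels are dominated by independent geometric variables. Summing (M1) over the visits to the levels above $i$, we see that, from any starting level above $i$,
\begin{equation}\label{e.over}
i-\ell(X_i)\ \text{ has an exponential tail.}
\end{equation}

\begin{lemma}\label{l.count}
In any of the three settings, let $\Gamma,\Gamma'$ be random circuits of constant sign, with $\Gamma$ inside $\Gamma'$. Suppose that $\Gamma$ surrounds $B_{j-T}$ and $\Gamma'\subset B_{j+T}$, where $j$ is fixed and $T$ has an exponential tail. Then $K(\Gamma,\Gamma')$ has an exponential tail. We allow $\Gamma=\{o\}$ when $T>j$, and $\Gamma'=\{\partial\}$ when $\ell(\Lambda)<j+T$.
\end{lemma}

\begin{proof}
Let $n_i$ count the times $t\ge1$ with $\ell(\Lambda_t)\ge\max(i,0)$. Then $n_i\le K(\partial,B_i)\le n_i+1$, so
\[
K(\Gamma,\Gamma')=K(\partial,\Gamma)-K(\partial,\Gamma')\le1+n_{j-T}-n_{j+T}.
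\]
On $\{T\le\eps t\}$, this is at most one plus the time spent at $2\eps t$ fixed levels. For small $\eps$, that exceeds $t$ with probability at most $Ce^{-ct}$.
\end{proof}

\section{Proof of Theorem \ref{t.main}}\label{s.main}

Write $W_\Lambda(w)=\E[w^K]$ for the chain started at $\Lambda$. In the plane, Lemma \ref{l.walk} gives $\E_\Lambda[e^{zh(x)}]=W_\Lambda(\cosh2z)$. The first ingredient says that $W_\Lambda$ depends essentially only on the level.

\begin{proposition}\label{p.comp}
Consider any Markov chain on domains with nonincreasing level and increments in $\{0,1\}$ that satisfies \textup{(M1)--(M3)}. For every $\eta>0$ there is $\eps>0$ such that for all complex $w$ with $|w-1|\le\eps$, no $W_\Lambda(w)$ vanishes, and
\[
|W_\Lambda(w)/W_{\Lambda'}(w)-1|\le\eta\quad\text{whenever }|\ell(\Lambda)-\ell(\Lambda')|\le1 .
\]
\end{proposition}

For the second ingredient, describe a column of the cylinder by its gradient, a sequence of $L$ signs with sum zero. Let $T_\theta$ be the transfer matrix on these sequences in which the step from column $i$ to column $i+1$ has weight $e^{\mathrm i\theta(h(i+1,0)-h(i,0))}$. The matrix $T_0$ is nonnegative and primitive. So for $\theta$ near $0$, $T_\theta$ has a simple dominant eigenvalue, with spectral projection $\Pi_\theta$. The \emph{overlap} is $S_L(\theta)=\tr(\Pi_\theta\Pi_0)$.

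\begin{proposition}\label{p.overlap}
There are $\delta,C>0$ such that for all large even $L$, $\log S_L$ extends holomorphically to $\{|\theta|<\delta\}$, and there
\[
\Big|\log S_L(\theta)+\frac{3\theta^2}{\pi^2}\log L\Big|\le C .
\]
\end{proposition}

Assuming the two propositions, we prove the theorem.

\begin{proof}[Proof of Theorem \ref{t.main}]
On the cylinder, define
\[
F_m(z)=\frac{\E[e^{z(h(0)-h(e_-))}]\;\E[e^{z(h(e_+)-h(0))}]}{\E[e^{z(h(e_+)-h(e_-))}]} .
\]
Let $\mathbf b$ be the indicator vector of the column states in which all even vertices have the same height. With $z=\mathrm i\theta$,
\[
F_m(z)=\frac{(\mathbf b^\top T_\theta^mT_0^m\mathbf b)(\mathbf b^\top T_0^mT_\theta^m\mathbf b)}{(\mathbf b^\top T_\theta^{2m}\mathbf b)(\mathbf b^\top T_0^{2m}\mathbf b)} .
\]
The projections have rank one and $\mathbf b^\top\Pi_0\mathbf b>0$. Hence $F_m(\mathrm i\theta)\to S_L(\theta)$ as $m\to\infty$, for $\theta$ in a neighbourhood of $0$ that may depend on $L$.

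We now estimate $F_m$ in a fixed disc. Let $\Gamma_{e_-}$ be the outermost $+$ circuit around $e_-$ within the columns up to $-L$, and define $\Gamma_{e_+}$ symmetrically. Let $\Gamma_o$ be the outermost $+$ circuit around $o=0$ within the box $B_J$. If one of them does not exist, put $\Gamma_a=\{a\}$. Denote their interiors by $\Lambda^a$, and the three regions in which they were sought by $B^a$. By Lemma \ref{l.rsw}(a), $T=\max_a(\ell(B^a)-\ell(\Lambda^a))$ has an exponential tail. By Lemma \ref{l.count} in the settings (C) and (C$'$), so does each $K(\Gamma_a,\Gamma_b)$.

The circuits are determined from outside. So for $a\neq b$ and $w=\cosh2z$,
\[
\E[w^{K(a,b)}]=\E\big[w^{K(\Gamma_a,\Gamma_b)}W_{\Lambda^a}(w)W_{\Lambda^b}(w)\big].
\]
By Proposition \ref{p.comp}, $W_{\Lambda^a}/W_{B^a}=e^{O(\eta(1+T))}$. Choosing $\eta$ and then $|z|$ small, we obtain
\begin{equation}\label{e.factor}
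\Big|\frac{\E[w^{K(a,b)}]}{W_{B^a}(w)W_{B^b}(w)}-1\Big|\le\frac12 .
\end{equation}
The factors belonging to $e_\pm$ cancel in $F_m$. Thus
\[
\log F_m(z)=2\log W_{B_J}(\cosh2z)+O(1)
\]
in a fixed disc, uniformly in $L$ and $m$. Here all logarithms are holomorphic and vanish at $z=0$. By Vitali's theorem, $\log F_m(\mathrm i\theta)$ converges in this disc to the extension of $\log S_L(\theta)$. Proposition \ref{p.overlap} now gives
\[
\log W_{B_J}(\cosh2z)=\frac{3z^2}{2\pi^2}\log L+O(1).
\]

Given $\Lambda$ and $x$, choose a large even $L$ comparable to $R$. Then $|\ell(\Lambda)-J|\le C$, so Proposition \ref{p.comp} shows that $\Psi_{\Lambda,x}$ is bounded in a fixed disc. It is even and vanishes at $0$, so it is $O(|z|^2)$. The bounds on cumulants follow from Cauchy's estimates.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.comp}]
Let $\Lambda,\Lambda'$ have levels in $\{j-1,j\}$, where $j\ge0$. We couple the two chains in rounds. If the smaller of the current levels is $i$, run each chain to $X_{i-3}$, and couple the two endpoints maximally. By \eqref{e.over}, each round lowers the smaller level by an amount with a conditional exponential tail. For the same reason it ends with the two levels within a constant $M$ of each other, with conditional probability at least $1/2$. In that case the next round ends in a common state with probability at least $c_M$, by (M3).

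The number of rounds needed to meet thus has an exponential tail. The common state $X$ has $\ell(X)<j$, and $j-\ell(X)$ has an exponential tail. By (M2), so do the sums $k,k'$ of the increments of the two chains before they reach $X$.

We argue by induction on $j$, starting from $W_\emptyset=1$. Let $Y$ be a fixed state of level $j-1$. The induction hypothesis gives $|W_X|\le(1+\eta)^{j-\ell(X)}|W_Y|$. We may assume $\eta$ is small, and then for $w$ near $1$,
\[
|W_\Lambda-W_{\Lambda'}|=\big|\E[(w^k-w^{k'})W_X]\big|\le C|w-1|\,|W_Y|,
\]
with $C$ independent of $j$. Comparing $\Lambda'$ with $Y$ in this way shows that $|W_{\Lambda'}|\ge|W_Y|/2$ when $C\eps\le1/2$. The induction closes if also $2C\eps\le\eta$.
\end{proof}

\section{The overlap}\label{s.bethe}

In this section we prove Proposition \ref{p.overlap}. Put $n=L/2$.

\medskip
\textbf{The Bethe ansatz.} For $\gamma\in[\pi/3,\pi/2]$, let $\mathsf A,\mathsf B,\mathsf C,\mathsf D$ be the entries of the monodromy matrix of one column, with weights
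\[
a=\cosh(u+\mathrm i\gamma/2),\qquad b=\cosh(u-\mathrm i\gamma/2),\qquad c=\sin\gamma .
\]
At $\gamma=\pi/3$ and $u=0$ the three weights are equal, and $e^{-\mathrm i\theta}\mathsf A+e^{\mathrm i\theta}\mathsf D$ is a multiple of $T_\theta$. For $\mu=(\mu_1,\dots,\mu_n)$, put $|\mu\rangle=\prod\mathsf B(\mu_k)|0\rangle$, $\langle\mu|=\langle0|\prod\mathsf C(\mu_k)$, and
\[
\tau=\tau^++\tau^-,\qquad
\tau^\pm(u)=e^{\mp\mathrm i\theta}\cosh^L(u\pm\mathrm i\gamma/2)\prod_k\frac{\sinh(u-\mu_k\mp\mathrm i\gamma)}{\sinh(u-\mu_k)} .
\]
Define the odd function $\phi_\alpha$ by $e^{\mathrm i\phi_\alpha(u)}=\sinh(\mathrm i\alpha-u)/\sinh(\mathrm i\alpha+u)$. For $0<\alpha\le\pi/2$ it is nondecreasing on $\R$, with limit $\pi-2\alpha$. Then
\[
\tau^+/\tau^-=(-1)^ne^{\mathrm i(Z-2\theta)},\qquad Z(u)=L\phi_{(\pi-\gamma)/2}(u)+\sum_k\phi_\gamma(u-\mu_k).
\]
We consider the Bethe equations
\begin{equation}\label{e.bethe}
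Z(\mu_j)=\pi(2j-n-1)+2\theta,\qquad 1\le j\le n .
\end{equation}
We use three classical facts about a solution with distinct roots \cite{Kor,Sla}. They are stated in \cite[Sections 2.1 and 4.2]{KKMST}, up to the sign of $\gamma$ and a shift of $u$ by $\mathrm i\pi/2$.
\begin{itemize}
\item The function $\tau$ is entire. The vectors $|\mu\rangle$ and $\langle\mu|$, if nonzero, are right and left eigenvectors of $e^{-\mathrm i\theta}\mathsf A(u)+e^{\mathrm i\theta}\mathsf D(u)$ with eigenvalue $\tau(u)$.
\item For real roots, $\langle\mu|\mu\rangle$ is a nonzero multiple of the Jacobian determinant of \eqref{e.bethe}.
\item For generic $\nu$, with a factor $f$ that does not depend on $\nu$,
\begin{equation}\label{e.slav}
\langle\mu|\nu\rangle=f\,\frac{\det[\partial_{\mu_j}\tau(\nu_k)]}{\det[1/\sinh(\nu_k-\mu_j)]}.
\end{equation}
\end{itemize}

\begin{lemma}
For $\gamma=\pi/3$ and $\theta=0$, \eqref{e.bethe} has a real solution $\lambda_1<\dots<\lambda_n$ such that $\langle\lambda|\lambda\rangle\neq0$ and $|\lambda\rangle$ is the Perron--Frobenius vector of $T_0$.
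\end{lemma}

\begin{proof}
We use continuation in $\gamma$, as in \cite{YY}. At $\gamma=\pi/2$ we have $\phi_\gamma=0$, and the solution is explicit. The components of $|\lambda\rangle$ are then proportional to $\det[e^{\mathrm i\pi(2j-n-1)x_k/L}]$, hence to $\prod_{k<l}\sin(\pi(x_l-x_k)/L)>0$. Here $x_1<\dots<x_n$ are the positions of the reversed arrows.

For every $\gamma$ in our range, $Z$ is strictly increasing and the Jacobian is strictly diagonally dominant. So real solutions are ordered and can be continued locally. They also stay bounded. Suppose that exactly the top $i\ge1$ roots tend to $+\infty$ along a sequence. Summing their equations gives in the limit $iL\gamma+i(n-i)(\pi-2\gamma)=\pi i(n-i)$, that is $2\gamma i^2=0$, which is false. The same applies at $-\infty$.

We thus obtain a continuous family of nonzero eigenvectors of primitive nonnegative matrices. The Perron--Frobenius eigenvalue is simple, so it is the corresponding eigenvalue throughout.
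\end{proof}

\medskip
\textbf{The untwisted roots.} From now on $\gamma=\pi/3$, so both phases in $Z$ equal $\phi:=\phi_{\pi/3}$. We have
\[
\phi'(u)=\frac{\sqrt3}{\cosh2u+1/2},\qquad\int\phi'=\frac{2\pi}3,\qquad|\phi''|\le2\phi' .
\]
We reserve $Z$ for the function associated with $\lambda$, and write $Z'_k=Z'(\lambda_k)$ and $q=\frac23\log L$. Note that $Z(\pm\infty)=\pm n\pi$ and $|Z''|\le2Z'$.

\begin{lemma}\label{l.roots}
We have $\lambda_n=q+O(1)$ and $\lambda_1=-q+O(1)$. For each $M$, $Z'(u)\ge c_Me^{3(q-|u|)/2}$ on $|u|\le q+M$. Moreover, for all real $u$,
\begin{equation}\label{e.row}
\sum_k\frac{\phi'(u-\lambda_k)}{Z'_k}\le\frac13\Big(1+\frac\pi{\sqrt3}\Big)<0.94 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\beta(u)=\#\{k:\lambda_k\le u\}-n/2-Z(u)/2\pi$. By \eqref{e.bethe}, $|\beta|\le1/2$. Integration by parts gives $Z=L\phi+\phi'*(Z/2\pi+\beta)$. The Fourier transform of $\phi'/2\pi$ is $1/(1+2\cosh(\pi\xi/3))$, so
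\[
\rho(u):=\sum_{i\ge1}(\phi'/2\pi)^{*i}(u)=\frac3{4\pi\cosh(3u/2)},\qquad
Z(u)=2\pi L\int_0^u\rho+2\pi(\rho*\beta)(u).
\]
The last term is at most $\pi/2$ in absolute value. Since $Z(\lambda_n)=n\pi-\pi$, we get $2\pi L\int_{\lambda_n}^\infty\rho\in[\pi/2,3\pi/2]$. This locates $\lambda_n$, and $\lambda_1$ is similar. The bound on $Z'$ follows from $Z'=2\pi L\rho+O(1)$ together with $Z'(u)\ge\phi'(u-\lambda_1)+\phi'(u-\lambda_n)$.

We next show that $Z'_j\ge2\sqrt3$. The case $\lambda_j<0$ is symmetric, so let $\lambda_j\ge0$. With $\chi=\pi/3-\phi$,
\[
L\chi(\lambda_j)+\sum_k\chi(\lambda_j-\lambda_k)=\pi(2n-2j+1).
\]
Each of the $n-j$ terms with $k>j$ is at most $2\pi/3$. So the other terms, whose arguments are nonnegative, sum to at least $\pi$. As $\phi'$ is log-concave, $\phi'/\chi$ is increasing, and its value at $0$ is $2\sqrt3/\pi$. Hence $Z_j'\ge2\sqrt3$.

Finally, consider the disjoint intervals $I_k=\{|Z-Z(\lambda_k)|<\pi\}$. If $I_k$ extends a distance $l\le\infty$ on one side of $\lambda_k$, then $\pi\le Z_k'(e^{2l}-1)/2$, so $1-e^{-2l}\ge2\pi/(Z_k'+2\pi)$. Using $|\phi''|\le2\phi'$ on both sides of $\lambda_k$, we get
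\[
\int_{I_k}\phi'(u-y)\,dy\ge\frac{2\pi\,\phi'(u-\lambda_k)}{Z'_k+2\pi}.
\]
Summing gives $\sum_k\phi'(u-\lambda_k)/(Z'_k+2\pi)\le1/3$. With $Z_k'\ge2\sqrt3$, this is \eqref{e.row}.
\end{proof}

For a small constant $p>0$, put $\psi(u)=\exp(-p(q-|\Re u|)_+)$ and $\psi_k=\psi(\lambda_k)$. This weight has bounded integral over $[-q,q]$, and $\psi(u)\le\psi(y)e^{p|u-y|}$. Errors of size $\psi$ will therefore contribute only $O(1)$. For absolutely continuous $g$ we have
\begin{equation}\label{e.quad}
\Big|\sum_k\frac{g(\lambda_k)}{Z'_k}-\frac1{2\pi}\int_\R g\Big|\le C\int_\R(|g|+|g'|)\psi .
\end{equation}
Indeed, on $[\lambda_1-1,\lambda_n+1]$ the difference is $\int(g/Z')\,d\beta$. Integrate by parts, using $|Z''|\le2Z'$ and $1/Z'\le C\psi$. The boundary terms and the rest of $\int g$ are covered because $\psi\ge c$ off $[\lambda_1,\lambda_n]$. In particular,
\begin{equation}\label{e.sums}
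\sum_k\frac1{Z'_k}=\frac q\pi+O(1),\qquad\sum_k\frac{\psi_k}{Z_k'}=O(1).
\end{equation}

Put $P_{jk}=\phi'(\lambda_j-\lambda_k)/Z'_k$. By \eqref{e.quad}, $\sum_kP_{jk}e^{|\lambda_j-\lambda_k|}\le C$, with $C$ independent of $p$. So by \eqref{e.row} and H\"older's inequality we can fix $p$ such that
\begin{equation}\label{e.contr}
\sum_kP_{jk}e^{2p|\lambda_j-\lambda_k|}\le0.95,\qquad\frac1{2\pi}\int\phi'(y)e^{3p|y|}dy\le\frac12 .
\end{equation}
In what follows $|\theta|\le\delta$, where $\delta$ is a constant that is small in terms of $p$.

\medskip
\textbf{The twisted roots.}

\begin{lemma}\label{l.twist}
The system \eqref{e.bethe} has a solution $\mu(\theta)$, holomorphic in $|\theta|<\delta$, with
\[
Z'_j\,(\mu_j(\theta)-\lambda_j)=3\theta+O(|\theta|\psi_j).
\]
Let $\tau_\theta$ and $Z_\theta$ be the associated functions. In the strip $|\Im u|\le\pi/6$, $\tau_0$ has no zero, and $r:=\tau_\theta/\tau_0$ satisfies $r=1+O(|\theta|\psi)$.
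\end{lemma}

\begin{proof}
Write $\mu_j=\lambda_j+\epsilon_j/Z'_j$. Then \eqref{e.bethe} reads $(1-P)\epsilon=2\theta-E(\epsilon)$, where $E$ is holomorphic for small $\|\epsilon\|_\infty$. Taylor's formula and \eqref{e.contr} give
\[
|E_j(\epsilon)|\le C\|\epsilon\|_\infty^2\Big(\frac1{Z'_j}+\sum_k\frac{P_{jk}}{Z'_k}\Big)\le C\|\epsilon\|_\infty^2\psi_j .
\]
Since $\|P\|_\infty\le0.95$, the contraction principle gives a holomorphic solution with $\|\epsilon\|_\infty\le C|\theta|$. By \eqref{e.quad}, $\sum_kP_{jk}=\frac13+O(\psi_j)$. Hence $(1-P)(\epsilon-3\theta)=O(|\theta|\psi)$. As $P\psi\le0.95\,\psi$, the first claim follows. It implies, by \eqref{e.quad}, that
\begin{equation}\label{e.Z}
Z_\theta-Z=O(|\theta|)\ \text{ in the strip},\qquad Z_\theta'(\mu_k)=Z'_k\,(1+O(|\theta|\psi_k)).
\end{equation}

Let $\mathfrak a=\tau_0^+/\tau_0^-=(-1)^ne^{\mathrm iZ}$. In the strip, $|\mathfrak a|<1$ above the real axis and $|\mathfrak a|>1$ below it. On the axis, $1+\mathfrak a$ vanishes exactly at the $\lambda_k$, and these zeros are simple and cancel the poles of $\tau_0^-$. So $\tau_0$ has no zero, and $r$ is bounded and holomorphic in the strip. The Poisson kernel of the strip decays at rate $3>p$. It therefore suffices to bound $r-1$ on the two boundary lines.

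Let $u=y+\mathrm i\pi/6$. Since $|e^{\mathrm i\phi(u)}|^2=1-\frac{3/2}{1+\cosh2y}$, we have $|\mathfrak a(u)|\le e^{-cZ'(y)}\le C\psi(u)$. For $y\ge\lambda_n$,
\[
|n\pi-Z(u)|\le C(n\pi-Z(y))\le Ce^{-2(y-\lambda_n)},
\]
and similarly for $y\le\lambda_1$. So $\mathfrak a(u)$ is close to $1$ when $|y|\ge q+M$ with $M$ large, while $|\mathfrak a(u)|\le1-c$ when $|y|\le q+M$. Thus $|1+\mathfrak a|\ge c$ on the line, and \eqref{e.Z} gives
\[
r=(1+O(|\theta|\psi))\,\tau_\theta^-/\tau_0^- .
\]
Let $g(u)=\log(\sinh(u+\mathrm i\pi/3)/\sinh u)$. The quotient has positive real part near our line, so $g$ runs from $-\mathrm i\pi/3$ to $\mathrm i\pi/3$ along it. Its derivatives are $O(e^{-2|y|})$. By the first claim and \eqref{e.quad},
\[
\log\frac{\tau^-_\theta}{\tau^-_0}=\mathrm i\theta+\sum_k\big(g(u-\mu_k)-g(u-\lambda_k)\big)
=\mathrm i\theta-\frac{3\theta}{2\pi}\cdot\frac{2\pi\mathrm i}3+O(|\theta|\psi)=O(|\theta|\psi).
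\]
The lower line is treated in the same way, with $\tau^+$ in place of $\tau^-$.
\end{proof}

By continuity, $\Pi_\theta=|\mu(\theta)\rangle\langle\mu(\theta)|/\langle\mu(\theta)|\mu(\theta)\rangle$ for $\theta$ near $0$. Hence
\begin{equation}\label{e.cross}
S_L(\theta)=\frac{\langle\lambda|\mu(\theta)\rangle\langle\mu(\theta)|\lambda\rangle}{\langle\lambda|\lambda\rangle\langle\mu(\theta)|\mu(\theta)\rangle}.
\end{equation}

\medskip
\textbf{Reduction to regular determinants.} With $t=e^{2y}$, define
\[
\kappa_\alpha(y)=\frac2\pi\,t^{1-p}\,\frac{\sin(\alpha+2\pi/3)-t\sin\alpha}{1+t+t^2},
\qquad\text{so that}\quad2\pi\kappa_0(y)=e^{-2py}\phi'(y).
\]
For two twists $\theta',\theta$, and with $\mu=\mu(\theta)$, let
\[
U^{\theta',\theta}_{lk}=\frac{\tau_\theta(\mu_k)}{\tau_{\theta'}(\mu_k)}\cdot\frac{2\pi\kappa_{\theta-\theta'}(\mu_l-\mu_k)}{Z'_\theta(\mu_k)} .
\]

\begin{lemma}\label{l.det}
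For $\theta$ near $0$,
\[
S_L(\theta)=\prod_k\frac{r(\lambda_k)}{r(\mu_k(\theta))}\cdot\frac{\det(1-U^{0,\theta})\det(1-U^{\theta,0})}{\det(1-U^{0,0})\det(1-U^{\theta,\theta})}.
\]
\end{lemma}

\begin{proof}
Take small $\theta'\ne\theta$, and put $\alpha=\theta-\theta'$, $x_j=e^{2\mu_j(\theta')}$, $y_k=e^{2\mu_k(\theta)}$ and $\omega=e^{2\pi\mathrm i/3}$. The two sets are disjoint, since $\frac{d}{d\theta}\mu_j(0)=2((1-P)^{-1}1)_j/Z_j'>0$. Let $Q'$ denote the derivative of $Q(w)=\prod(w-y_k)$, and let $\tilde Q(w)=\prod(w-x_j)$.

In the variable $w=e^{2u}$, $\tau^\pm_{\theta'}$ equals $e^{\mp\mathrm i\theta'}\tilde Q(\omega^{\mp1}w)/\tilde Q(w)$ times a function that does not depend on the roots. Therefore
\[
\partial_{x_j}\tau_{\theta'}(y_k)=\frac{\tau_{\theta'}(y_k)}{y_k-x_j}-\frac{\tau^+_{\theta'}(y_k)}{\bar\omega y_k-x_j}-\frac{\tau^-_{\theta'}(y_k)}{\omega y_k-x_j}.
\]
Put $s_l=\tilde Q(y_l)/Q'(y_l)$. Partial fractions give
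\[
\frac1{w-x_j}=\frac{Q(w)}{\tilde Q(w)}\sum_l\frac{s_l}{(w-y_l)(y_l-x_j)} .
\]
Let $R_k$ be the residue of $\tau_\theta^+$ at $w=y_k$; that of $\tau^-_\theta$ is $-R_k$. Then
\[
\tau^\pm_{\theta'}(y_k)\,\frac{Q(\omega^{\mp1}y_k)}{\tilde Q(\omega^{\mp1}y_k)}=\pm e^{\pm\mathrm i\alpha}\frac{R_k}{s_k}.
\]
From $\tau_\theta=\tau_\theta^+(1+(-1)^ne^{-\mathrm i(Z_\theta-2\theta)})$ we find $R_k=-2\mathrm iy_k\tau_\theta(y_k)/Z'_\theta(\mu_k)$.

So the matrix $[\partial_{x_j}\tau_{\theta'}(y_k)]$ is the Cauchy matrix $[1/(y_l-x_j)]$ times the matrix with entries
\[
\tau_{\theta'}(y_k)\delta_{lk}-\frac{s_l}{s_k}R_k\Big(\frac{e^{\mathrm i\alpha}}{\bar\omega y_k-y_l}-\frac{e^{-\mathrm i\alpha}}{\omega y_k-y_l}\Big).
\]
Divide column $k$ by $\tau_{\theta'}(y_k)$, and multiply entry $(l,k)$ by $(s_k/s_l)(y_l/y_k)^{1-p}$, which is a conjugation. The result is $1-U^{\theta',\theta}$. Hence \eqref{e.slav} becomes
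\[
\langle\mu(\theta')|\mu(\theta)\rangle=f(\theta')\,e^{\sum_j(\mu_j(\theta')-\mu_j(\theta))}\prod_k\tau_{\theta'}(\mu_k(\theta))\,\det(1-U^{\theta',\theta}).
\]
By continuity this also holds for $\theta'=\theta$. Substitute it in \eqref{e.cross}.
\end{proof}

\medskip
\textbf{Asymptotics of the determinants.}

\begin{proof}[Proof of Proposition \ref{p.overlap}]
We estimate the right side of Lemma \ref{l.det} for all $|\theta|<\delta$. By Lemma \ref{l.twist} and Cauchy's estimate, $\log r(\lambda_k)-\log r(\mu_k)=O(\psi_k/Z_k')$. So the logarithm of the product is $O(1)$, by \eqref{e.sums}.

Let $U$ be one of the four matrices, and let $\kappa=\kappa_\alpha$ be its kernel, where $\alpha\in\{0,\pm\theta\}$. Near the real axis, $\kappa$ and $\kappa'$ are $O(e^{-2p|y|})$, and $\kappa-\kappa_0=O(|\theta|e^{-2p|y|})$. Lemma \ref{l.twist} and \eqref{e.Z} give
\begin{equation}\label{e.U}
U_{lk}=\frac{2\pi\kappa(\lambda_l-\lambda_k)+O(|\theta|\psi_ke^{-p|\lambda_l-\lambda_k|})}{Z'_k}.
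\end{equation}
By \eqref{e.contr} and \eqref{e.quad}, for small $\delta$ we have
\[
\max_l\sum_k|U_{lk}|\le\zeta,\qquad\int|\kappa(y)|e^{p|y|}dy\le\zeta,\qquad\text{where }\zeta=0.96 .
\]
It follows that $\int(|\kappa^{*i}|+|(\kappa^{*i})'|)e^{p|y|}dy\le C\zeta^i$ for $i\ge1$.

Let $V^{(i)}_{lk}=2\pi\kappa^{*i}(\lambda_l-\lambda_k)/Z'_k$. Apply \eqref{e.U} and \eqref{e.quad} to the sum defining the product $UV^{(i)}$. This gives
\[
|(UV^{(i)}-V^{(i+1)})_{lk}|\le C\zeta^i\psi_k/Z'_k,\qquad|(U-V^{(1)})_{lk}|\le C\psi_k/Z'_k .
\]
Left multiplication by $U$ contracts the supremum norm of each column by $\zeta$. Telescoping, we get $|(U^i-V^{(i)})_{kk}|\le Ci\zeta^i\psi_k/Z'_k$. By \eqref{e.sums},
\[
\tr U^i=2q\,\kappa^{*i}(0)+O(i\zeta^i).
\]
Put $\hat\kappa_\alpha(\xi)=\int\kappa_\alpha(y)e^{2\mathrm i\xi y}dy$. Summing the series for the logarithm yields
\[
\log\det(1-U)=\frac{2q}\pi I(\alpha)+O(1),\qquad I(\alpha)=\int_\R\log(1-\hat\kappa_\alpha(\xi))\,d\xi .
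\]

It remains to compute $I$. We use $\int_0^\infty\frac{t^{s-1}dt}{1+t+t^2}=\frac{2\pi}{\sqrt3}\frac{\sin(\pi(1-s)/3)}{\sin\pi s}$ for $0<\Re s<2$. With $w=p-\mathrm i\xi$, it gives
\[
1-\hat\kappa_\alpha(\xi)=1-\frac{\sin(\pi w/3-\alpha)}{\sin\pi w}=\frac{2\cos(2\pi w/3-\alpha/2)\sin(\pi w/3+\alpha/2)}{\sin\pi w}.
\]
Therefore
\[
I''(\alpha)=-\frac14\int_\R\Big(\frac1{\cos^2(2\pi w/3-\alpha/2)}+\frac1{\sin^2(\pi w/3+\alpha/2)}\Big)d\xi=-\frac14\Big(\frac3\pi+\frac6\pi\Big).
\]
We conclude that
\[
\log S_L(\theta)=\frac{2q}\pi\big(I(\theta)+I(-\theta)-2I(0)\big)+O(1)=-\frac{3\theta^2}{\pi^2}\log L+O(1).
\]
Every logarithm above is holomorphic in $|\theta|<\delta$, which gives the required extension.
\end{proof}

\section{The local limit theorem}\label{s.local}

In this section we prove Theorem \ref{t.local}. We first need a version of Lemma \ref{l.walk} with unit steps.

\begin{lemma}\label{l.unit}
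Under $\P_\Lambda$, $h(x)$ has the law of a simple random walk at an independent even time $K'$.
\end{lemma}

\begin{proof}
Consider the edges of $\G$ whose two adjacent faces have different heights. The height is constant along them. If they join $x$ to $\Lambda^c$, then $h(x)=0$ and we stop. Otherwise the cluster they attach to $\Lambda^c$ is separated from $x$ by a circuit of odd vertices of constant height $\pm1$. The outermost such circuit is determined from outside, and inside it $h$ is uniform with constant boundary condition.

Repeat with the parities exchanged, counting $\{x\}$ as an even circuit, and continue until the procedure stops. Reflecting the heights inside one of these circuits preserves the measure and all later circuits. So the successive differences are independent uniform signs, independent of the circuits.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.local}(i)]
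We use the saddle point argument that is standard for mod-Gaussian estimates \cite{FMN}. With $t=k/v$,
\[
\P_\Lambda[h(x)=k]=\frac1\pi\int_{-\pi/2}^{\pi/2}\E_\Lambda\big[e^{(t+\mathrm is)(h(x)-k)}\big]ds .
\]
For $|s|\le\delta/2$ and small $t$, Theorem \ref{t.main} shows that the integrand is
\[
e^{-k^2/2v+\Psi(t)}e^{-vs^2/2}\big(1+\mathrm is\Psi'(t)+O(s^2)\big).
\]
This range contributes $\sqrt{2/\pi v}\,e^{-k^2/2v+\Psi(t)}(1+O(1/v))$, and $\Psi(t)=O(k^2/v^2)$.

For the other $s$ and small $t$, we have $|\cosh(t+\mathrm is)|^2=\cosh^2t-\sin^2s\le\cos^2(\delta/4)$. By Lemma \ref{l.unit} and Theorem \ref{t.main},
\[
\big|\E_\Lambda[e^{(t+\mathrm is)h(x)}]\big|\le\E[\cos(\delta/4)^{K'}]=\E_\Lambda[e^{\mathrm i\delta h(x)/4}]\le Ce^{-cv}.
\]
This range thus contributes at most $Ce^{-k^2/v-cv}$, which is negligible.
\end{proof}

For part (ii) we continue Theorem \ref{t.main} analytically along the real axis.

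\begin{lemma}\label{l.real}
In the plane, let $\Lambda,\Lambda'$ have levels $j>i\ge-1$. As $j-i\to\infty$, uniformly in these domains and in bounded real $t$,
\[
\log\frac{W_\Lambda(\cosh2t)}{W_{\Lambda'}(\cosh2t)}=(j-i)\Big(\frac{3t^2\log2}{2\pi^2}+o(1)\Big).
\]
\end{lemma}

\begin{proof}
Fix a real $w\ge1$; constants may now depend on it. We first claim that
\begin{equation}\label{e.harnack}
W_{\Lambda'}(w)\le wW_\Lambda(w)\ \text{ if }\Lambda'\subset\Lambda,\qquad W_\Lambda(w)\le CW_{B_j}(w)\ \text{ if }\ell(\Lambda)\le j+1 .
\end{equation}
For the first bound, couple $\mu^+_\Lambda$ above $\mu^-_{\Lambda'}$ so that they agree inside the outermost $+$ circuit of the lower configuration. The lower value of $K$ then exceeds the upper one by at most $1$.

For the second, let $d(\Lambda)$ be the $\ell^\infty$ distance from $x$ to $\Lambda^c$. For $0<\eps<1$,
\begin{equation}\label{e.eps}
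\P[d(\Lambda_1)>(1-\eps)d(\Lambda)]\le C\eps^c,\qquad\P[\Gamma_1\not\subset B_j]\le C\eps^c\ \text{ if }d(\Lambda)\le\eps2^j .
\end{equation}
The first estimate is trivial when $d(\Lambda)<1/\eps$, since $d$ decreases at every step. Otherwise consider the dyadic annuli around a nearest point of $\Lambda^c$, with radii between $2\eps d(\Lambda)$ and $d(\Lambda)/4$. A $+$ circuit in any of them meets $\Lambda^c$ and forces $d(\Lambda_1)\le(1-\eps)d(\Lambda)$. For the second estimate, a $+$ circuit around $x$ in $B_j$ that meets $\Lambda^c$ confines $\Gamma_1$. In both cases there are $\log_2(1/\eps)-C$ annuli to try, so Lemma \ref{l.rsw}(a) and monotonicity give \eqref{e.eps}.

Call a step good if it avoids the relevant event in \eqref{e.eps}: the second if $d\le\eps2^j$, and the first otherwise. After $C_\eps$ good steps the chain is inside $B_j$. Choose $\eps$ with $C\eps^cw\le1/2$. Then the time $\nu$ needed to get inside $B_j$ satisfies $\E[w^\nu]\le C$, and the first bound in \eqref{e.harnack} gives the second.

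Now tilt the law of the chain by $w^K/W_\Lambda(w)$. The result is again a Markov chain. Up to a stopping time with state $X$ and accumulated increment $k$, its density is $w^kW_X(w)/W_\Lambda(w)$. By \eqref{e.harnack}, the one-step density is at most $w^2$, so (M1) persists. The density is at least $c_M$ whenever the level has dropped by at most $M$. Since larger drops are unlikely by \eqref{e.over}, (M2) and (M3) persist too.

The generating function of the tilted chain at $w'/w$ is $W_\Lambda(w')/W_\Lambda(w)$. Apply Proposition \ref{p.comp} to it, and cover a bounded range of $w$ by finitely many discs. We find that
\[
(j-i)^{-1}\log\big(W_\Lambda(\cosh2z)/W_{\Lambda'}(\cosh2z)\big)
\]
is holomorphic and uniformly bounded in a fixed neighbourhood of any given real segment around $0$. By Theorem \ref{t.main} it converges near $0$ to $3z^2\log2/2\pi^2$. Vitali's theorem completes the proof.
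\end{proof}

\begin{proof}[Proof of Theorem \ref{t.local}(ii)]
Taking $\Lambda'=\emptyset$ gives $\log\E_\Lambda[e^{th(x)}]=vt^2/2+o(v)$ for every real $t$. By the G\"artner--Ellis theorem, $h(x)/v$ satisfies a large deviation principle with speed $v$ and rate $a^2/2$, along any sequence with $R\to\infty$. This gives the upper bound. By Lemma \ref{l.unit}, $\P_\Lambda[h(x)=k]$ is nonincreasing in even $k\ge0$. So it is at least $\P_\Lambda[k\le h(x)\le k+\eps v]/(1+\eps v)$ for every $\eps>0$, which gives the lower bound.
\end{proof}

\section{The multivariate CLT and the maximum}\label{s.multi}

\begin{proof}[Proof of Theorem \ref{t.multi}]
Choose disjoint boxes $B^i\subset D_N$ of radius comparable to $N$ around the $x_{i,N}$. Let $\Gamma^i$ be the outermost $+$ circuit around $x_{i,N}$ in $B^i$, or $\{x_{i,N}\}$ if there is none, and let $\Lambda^i$ be its interior. The expectation equals
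\[
\E\Big[\prod_ie^{z_ih(\Gamma^i)}W_{\Lambda^i}(\cosh2z_i)\Big].
\]
The variables $\ell(B^i)-\ell(\Lambda^i)$ and $|h(\Gamma^i)|\le2K(\partial,\Gamma^i)$ have exponential tails, by Lemmas \ref{l.rsw} and \ref{l.count}. As in \eqref{e.factor}, for small $z_i$ the ratio of the expectation to $\prod_iW_{B^i}(\cosh2z_i)$ is within $1/2$ of $1$. Now apply Theorem \ref{t.main} to each box.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.max}]
Put $g=3/\pi^2$. By Lemma \ref{l.real} and Markov's inequality, $\P[h(x)\ge a\log N]\le N^{-a^2/2g+o(1)}$ uniformly in $x\in D_N$. A union bound shows that $\max h\le a\log N$ with high probability if $a>2\sqrt g$.

For the lower bound, fix $0<a<2\sqrt g$. We use a branching argument, as for the discrete GFF in \cite{BDG}. Call a circuit of $\G$ of constant height a \emph{$j$-circuit at $y$} if it lies in the box $B_j$ around $y$ and surrounds the box $B_{j-M}$. The constant $M$ is chosen next.

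Start the chain from a domain of level $j+O(M)$ around $y$. Stop it at the first circuit that lies in $B_{j-s}$, and let $H$ be the height of this circuit. Let $\mathcal G$ be the event that it is a $(j-s)$-circuit. For $t$ near $a/g$, tilt the chain with $w=\cosh2t$. By \eqref{e.over}, \eqref{e.eps} and (M1), we can fix $M$ so that $\mathcal G$ has tilted probability at least $1/2$ for all large $s$ and all $j>s+M$. By \eqref{e.harnack} and Lemma \ref{l.real},
\[
\E[e^{tH};\mathcal G]\asymp\frac{W_\Lambda(w)}{W_{B_{j-s}}(w)}=2^{s(gt^2/2+o(1))}\qquad(s\to\infty).
\]
The G\"artner--Ellis lower bound then gives, uniformly in $j$ and the domain,
\begin{equation}\label{e.child}
\P[H\ge as\log2,\ \mathcal G]\ge2^{-s(a^2/2g+o(1))}.
\end{equation}

Inside a $j$-circuit at $y$, place $c4^s$ disjoint boxes $B_{j-s}$ with centres in the box $B_{j-M-1}$ around $y$. In each of them, take the outermost $(j-s)$-circuit whose height exceeds that of the given circuit by at least $as\log2$, if there is one, and call it a child. Since $a^2/2g<2$, \eqref{e.child} lets us fix $s$ so that the mean number of children is always at least $2$. Their number is bounded, so some $\vartheta<1$ satisfies $\E[\vartheta^{\#\text{children}}]\le\vartheta$ for every parent.

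The children are determined from outside, so their interiors are conditionally independent, with constant boundary conditions. Thus $\vartheta$ raised to the size of each generation is a supermartingale. With probability at least $1-\vartheta$ the population survives for $j/s-O(1)$ generations. It then produces a height at least $aj\log2-O(1)$ above that of the ancestor.

Finally, fix a large $k$, and take $k$ disjoint boxes $B_j$ in $D_N$ with $j=\log_2N-O_k(1)$. By Lemma \ref{l.rsw}(a), at least $ck$ of them contain a $+$ $j$-circuit, with probability at least $1-Ce^{-ck}$. By Lemma \ref{l.count}, the heights of the outermost such circuits are tight as $N\to\infty$. Their interiors give independent trials. Letting $N$ and then $k$ tend to infinity shows that $\max h\ge(a-o(1))\log N$ with high probability.
\end{proof}

\section{Open questions}\label{s.open}

\textbf{The constant term.} If the distance $R$ is replaced by the conformal radius of $\Lambda$ seen from $x$, we expect $\Psi_{\Lambda,x}$ to converge to a function that does not depend on the domain. We have only proved that it is bounded. Along the present lines, convergence would require a limit for the extreme Bethe roots, and a scaling limit on the cylinder of the kind announced in \cite{ADHLM}.

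\medskip
\textbf{Bounded error on the whole real line.} For large real $z$ our error term is $o(\log R)$ rather than $O(1)$. A bounded error at $z=2\pi/\sqrt3$ would be a first step towards the $\log\log N$ correction to the maximum.

\medskip
\textbf{Other weights.} The estimate \eqref{e.row} was proved for $c=1$ only. We expect Theorem \ref{t.main} to hold for all $c\in(0,2)$, with $3/\pi^2$ replaced by $1/(2\pi\arcsin(c/2))$. At $c=2$ a marginal perturbation is predicted to produce unbounded corrections.

\end{document}
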